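\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,{\rm d}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{assumption}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Rayleigh pulses and the lifespan of small elastic waves\\ in a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

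\begin{document}
\maketitle

\begin{abstract}
We study three-dimensional nonlinear elastodynamics in a half-space with a free surface. For smooth compactly
supported data of size $\eps$ we prove that the lifespan satisfies $\liminf\eps^2T_\eps\ge c\,\tau_*^2/4$. Here $c$
is the Rayleigh speed and $\tau_*$ is the lifespan of a nonlocal Burgers equation whose datum is the Rayleigh pulse
radiated by the linear solution. On this time scale the solution is the sum of linear body waves and of a pulse
governed by that equation, with error $O(\eps^2|\log\eps|)$ in energy. We also justify weakly nonlinear geometric
optics for Rayleigh pulses driven from the boundary in three dimensions, which had been done only in two. Both
proofs rely on the moment-zero approximations that Coulombel and Williams used for amplified pulses. For the
lifespan, the low frequency cutoff has to shrink as time increases.
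\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

This paper is about waves of small amplitude in an elastic solid bounded by a plane. Such a boundary carries
Rayleigh waves, so the uniform Lopatinskii condition fails in the elliptic region. Rayleigh waves spread over the
surface only and decay like $t^{-1/2}$, while body waves decay like $t^{-1}$. They are therefore the first to feel
the nonlinearity.

On $\Omega=\{x=(x',z)\in\R^2\times\R: z>0\}$, consider the following problem for the displacement $u(t,x)\in\R^3$:
\begin{align}\label{el}
\begin{split}
&(a)\;\;\partial_t^2u-\dv\Sigma(\nabla u)=0\quad\text{in }\Omega,\\
&(b)\;\;\Sigma(\nabla u)\,e_3=g\quad\text{on }z=0.
\end{split}
\end{align}
The stress $\Sigma=DW$ derives from a stored energy $W$. We consider two kinds of data. The first is a small
buried disturbance under a free surface:
\begin{equation}\label{data1}
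g=0,\qquad (u,\partial_tu)|_{t=0}=\eps\,(u_0,u_1),\qquad u_0,u_1\in C_c^\infty(\Omega).
\end{equation}
The second is a short pulse of traction that moves at the Rayleigh speed $c$:
\begin{equation}\label{data2}
g=\eps^2\,G\Big(t,x',\frac{x_1-ct}{\eps}\Big),\qquad u=0\text{ for }t\le0 .
\end{equation}
Here $G(t,x',\theta)$ is smooth, vanishes for $t\le0$ and for $(t,x')$ outside a compact set, and decreases rapidly
in $\theta$ with all its derivatives. Two questions arise in each case.

\medskip
(1)\; Does the smooth solution survive until the Rayleigh wave becomes nonlinear? The relevant time is of order
$\eps^{-2}$ for \eqref{data1} and of order $1$ for \eqref{data2}.

(2)\; If so, does it follow the amplitude equation of the formal theory for as long as that equation has a smooth
solution?
\medskip

In all of $\R^3$, John \cite{J2} proved that small elastic waves exist for a time $\exp(C/\eps)$; see also
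Klainerman and Sideris \cite{KS}. Sideris \cite{S} and Agemi \cite{A} obtained global solutions under a null
condition, and Metcalfe \cite{M} extended almost global existence to the exterior of a clamped obstacle. These
proofs use the decay rate $t^{-1}$, which is false when the surface is free. For \eqref{el}, \eqref{data1} we know
of no earlier bound beyond $T_\eps\gtrsim\eps^{-1}$, which follows from the local theory \cite{SN,K}. Our model is
the theorem of John \cite{J1} and H\"ormander \cite{Ho} for scalar wave equations without boundary, where the
lifespan is bounded below by that of a Burgers equation.

The amplitude equation for Rayleigh waves was derived formally in \cite{L,PT,H1}, and with cylindrical spreading in
\cite{SHIZ}. Its local solvability is due to Hunter \cite{H2} and Benzoni-Gavage \cite{B}. Coulombel and Williams
\cite{CW2} justified it for the pulses \eqref{data2} in two space dimensions. Their proof uses Kreiss symmetrizers,
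and it left open the three-dimensional case, where the double shear speed splits under strain. Wheeler and Williams
\cite{WW} treated \emph{periodic wavetrains} in every dimension by combining energy estimates with approximate
solutions of arbitrarily high order. That construction does not apply to pulses, whose spectrum reaches the origin.

We answer both questions affirmatively for both kinds of data. Our starting point is the error analysis of
Coulombel and Williams for amplified pulses in semilinear problems \cite{CW1}, which builds on an idea of Alterman
and Rauch \cite{AR} and is also used in \cite{CW2}. One removes the frequencies below $p$ from the source of the
corrector, which gives it moment zero. One then balances the resulting error $\sqrt p$ against the growth of the
corrector as $p\to0$.

\subsection{Assumptions}

\begin{assumption}\label{ass}
The function $W$ is smooth near $0\in\R^{3\times3}$, satisfies $W(QFQ^T)=W(F)$ for all rotations $Q$, and
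\[
W(F)=\tfrac\lambda2(\tr F)^2+\tfrac\mu4|F+F^T|^2+O(|F|^3),\qquad \lambda>0,\ \mu>0 .
\]
\end{assumption}

We write $\Sigma(F)=\bC F+N(F,F)+O(|F|^3)$, where $N(F_1,F_2):F_3=\frac12D^3W(0)(F_1,F_2,F_3)$ is symmetric in its
three arguments. Korn's inequality gives $\int_\Omega\bC\nabla v:\nabla v\gtrsim\|\nabla v\|^2$ for
$v\in H^1(\Omega)$. Throughout, $\|\cdot\|$ is an $L^2$ norm, $\partial=(\partial_t,\nabla)$, and
$\langle s\rangle=1+|s|$. At a fixed time we set
\[
|v|_m=\sum_{|\alpha|\le m}\|\partial^\alpha v\|_{L^2(\Omega)},\qquad
|v|_{m,\infty}=\sum_{|\alpha|\le m}\|\partial^\alpha v\|_{L^\infty(\Omega)} .
\]

\medskip\noindent\textbf{Rayleigh waves.}
For profiles depending on $(\theta,z)\in\R\times\R_+$, put $\nabla_0V=\partial_\theta V\otimes e_1+\partial_zV\otimes e_3$
and $\dv_0K=\partial_\theta Ke_1+\partial_zKe_3$. A hat denotes the transform $\int e^{-ik\theta}(\cdot)\dd\theta$.
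For $k\ne0$ let $\nabla_k\Phi=ik\Phi\otimes e_1+\Phi'\otimes e_3$. The self-adjoint operator on $L^2(\R_+;\C^3)$
defined by the form $\int\bC\nabla_1\Phi:\overline{\nabla_1\Phi}\dd z$ on $H^1(\R_+)$ has spectrum
\begin{equation}\label{spec}
\{c^2\}\cup[\mu,\infty),\qquad 0<c^2<\mu,
\end{equation}
and the eigenvalue $c^2$ is simple; see \cite{DG}. Its normalized eigenfunction $R(z)$ is a combination of two
decaying exponentials, and $R\cdot e_2=0$. Let $R_k(z)=R(kz)$ and $R_{-k}=\overline{R_k}$ for $k>0$. A real
amplitude $a(\theta)$ determines a displacement $\cR a$ and its gradient $E[a]$ by
\begin{equation}\label{defR}
\widehat{\cR a}=|k|^{-1/2}\,\hat a\,R_k,\qquad \widehat{E[a]}=|k|^{-1/2}\,\hat a\,\nabla_kR_k .
\end{equation}
With this normalization,
\begin{equation}\label{Eb}
\|E[a]\|=\text{const}\,\|a\|,\qquad \|E[a]\|_{L^\infty}\lesssim\int|k|^{1/2}|\hat a|\dd k\lesssim\|a\|_{H^2}.
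\end{equation}
We define a symmetric trilinear form $\cT$ and a bilinear operator $B$ by
\begin{equation}\label{defB}
\cT(a_1,a_2,a_3)=\int_\R B(a_1,a_2)\,a_3\dd\theta=\iint N(E[a_1],E[a_2]):E[a_3]\dd\theta\dd z .
\end{equation}
The \emph{amplitude equation} for $a(\tau,y,\theta)$, in which $y$ is a parameter, is
\begin{equation}\label{amp}
2c\,\partial_\tau a+\partial_\theta B(a,a)=h .
\end{equation}

\medskip\noindent\textbf{The radiated pulse.}
Let $Q_\varphi$ be the rotation of angle $\varphi$ about $e_3$, let $\nu_\varphi=Q_\varphi e_1$, and write
$x'=r\nu_\varphi$. We denote by $\cA$ the space of real functions $a(\varphi,\theta)$ on $S^1\times\R$ such that
\begin{equation}\label{classA}
|(k\partial_k)^j\partial_\varphi^l\hat a|\le C_{j,l,n}\,|k|\langle k\rangle^{-n}\quad\text{for all }j,l,n .
\end{equation}
Each $a\in\cA$ gives an exact solution of the linear traction-free problem,
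\begin{equation}\label{defW}
\cW[a](t,x)=\re\frac{e^{i\pi/4}}{\pi\sqrt{2\pi}}\int_0^\infty\!\!\int_{S^1}
e^{ik(\nu_\alpha\cdot x'-ct)}\,\hat a(\alpha,k)\,Q_\alpha R(kz)\dd\alpha\dd k ,
\end{equation}
which behaves like $r^{-1/2}Q_\varphi\cR a(\varphi,r-ct,z)$ for large $t$. The linear solution with data
$(u_0,u_1)$ equals $u_B+\cW[a_0]$, where $u_B$ consists of body waves (Appendix \ref{lin}) and
\begin{equation}\label{a0}
\hat a_0(\varphi,k)=\frac{e^{-i\pi/4}\,k}{2\sqrt{2\pi}}\int_\Omega e^{-ik\nu_\varphi\cdot x'}
\Big(ku_0+\frac icu_1\Big)\cdot Q_\varphi\overline{R(kz)}\dd x,\qquad k>0 .
\end{equation}
Since the data have compact support in $z>0$, we have $a_0\in\cA$.

\subsection{Main results}

Fix a smooth nondecreasing function $s(t)$ that vanishes for $t\le1/2$ and equals $2\sqrt{t/c}$ for $t\ge1$. In both
theorems $\tau_*\in(0,\infty]$ is the lifespan of the smooth solution of \eqref{amp} given by Proposition
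\ref{exist}.

\begin{theo}\label{main}
Under Assumption \ref{ass}, let $T_\eps$ be the lifespan of the smooth solution $u$ of \eqref{el}, \eqref{data1}.
Let $a(\tau,\varphi,\theta)$ solve \eqref{amp} with $h=0$ and $a(0)=a_0$. Then
\begin{equation}\label{life}
\liminf_{\eps\to0}\eps^2\,T_\eps\ge\frac{c\,\tau_*^2}{4}.
\end{equation}
More precisely, fix $0<\tau_1<\tau_*$ and put $T=c\tau_1^2/(4\eps^2)$. For small $\eps$ we have $T_\eps>T$ and
\begin{equation}\label{err1}
\sup_{0\le t\le T}\Big|\partial\Big(u-\eps u_B-\eps\,\cW[a(\eps s(t))]\Big)\Big|_7\le C\,\eps^2|\log\eps| .
\end{equation}
Moreover,
\begin{equation}\label{bkm}
\lim_{\eps\to0}\int_0^{T}\|\partial_t\nabla u\|_{L^\infty}\dd t=c\int_0^{\tau_1}\|\partial_\theta E[a(\tau)]\|_{L^\infty}\dd\tau ,
\end{equation}
and if $\tau_*<\infty$ the right side tends to infinity as $\tau_1\to\tau_*$.
\end{theo}

\begin{theo}\label{main2}
Under Assumption \ref{ass}, set $G_0(\tau,y,\theta)=G(\tau,c\tau,y,\theta)$. Let $a(\tau,y,\theta)$ solve
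\eqref{amp} with $a=0$ for $\tau\le0$ and
\begin{equation}\label{forcing}
\hat h=-ik\,|k|^{-1/2}\,\hat G_0\cdot\overline{R_k(0)} .
\end{equation}
Fix $0<\tau_1<\tau_*$. For small $\eps$, the problem \eqref{el}, \eqref{data2} has a smooth solution on
$[0,\tau_1]$. With $E_\eps=E[a]\big(t,x_2,\frac{x_1-ct}\eps,\frac z\eps\big)$ we have, uniformly on that interval,
\[
\|\nabla u-\eps E_\eps\|_{L^\infty}\le C\,\eps^{3/2}|\log\eps|^{1/2},\qquad
\|\nabla u-\eps E_\eps\|_{L^2}\le C\,\eps^{3}|\log\eps|^{1/2}.
\]
\end{theo}

The leading term $\eps E_\eps$ has size $\eps$ in $L^\infty$ and $\eps^2$ in $L^2$. Neither theorem places a
smallness or moment condition on $u_0$, $u_1$ or $G$.

\begin{rem}
a) The left side of \eqref{bkm} is part of the integral that governs continuation in Theorem \ref{local} below.
When $\tau_*<\infty$, the constant in \eqref{life} is thus the largest one for which this integral stays bounded
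uniformly in $\eps$. We do not prove an upper bound for $T_\eps$, nor that $\tau_*$ can be finite.

b) If $B(a_0,a_0)\ne0$, then \eqref{err1} shows that at times of order $\eps^{-2}$ the solution differs from the
linear one by an amount comparable to its own size. The operator $B$ vanishes identically only for exceptional
materials. Indeed, adding $\gamma(\det(I+F)-1)^3$ to $W$ adds $3\gamma\iint\prod_j\tr E[a_j]$ to $\cT$. The Fourier
kernel of this form has modulus proportional to $|k_1k_2k_3|^{1/2}/(|k_1|+|k_2|+|k_3|)$, so $B\ne0$ for all but at
most one $\gamma$.
\end{rem}

The rest of this introduction describes the three parts of the argument. They are carried out in Sections
\ref{prof}, \ref{exact} and \ref{error} for Theorem \ref{main}, and adapted to Theorem \ref{main2} in Section
\ref{ext}.

\subsection{Exact solutions}

We use the following local result.\footnote{The references treat domains with compact boundary. Our data have
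compact support, so finite speed of propagation reduces the half-space to that case.}

\begin{theo}[\cite{SN,K}]\label{local}
There is $\eta_0>0$ with the following property. For small $\eps$, the problem \eqref{el} with data \eqref{data1}
or \eqref{data2} has a unique local smooth solution, compactly supported in $x$ on bounded time intervals. It
extends beyond a finite time $T$ if $\|\nabla u\|_{L^\infty}\le\eta_0$ on $[0,T)$ and
$\int_0^T\|\partial^2u\|_{L^\infty}\dd t<\infty$.
\end{theo}

We reach long times by comparing $u$ with an approximate solution, whose error we split into a force and a stress.

\begin{defn}\label{resid}
A function $U\in C^\infty([0,T];H^\infty(\Omega))$ has \emph{residual} $(f,F)$ if
\[
\partial_t^2U-\dv\big(\Sigma(\nabla U)-F\big)=f\ \text{ in }\Omega,\qquad
\big(\Sigma(\nabla U)-F\big)e_3=g\ \text{ on }z=0 .
\]
\end{defn}

For errors of this form, the energy identity for $w=u-U$ has no boundary term. No symmetrizer is needed, and the
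multiplicities of the characteristics play no role.

\subsection{Derivation of the profile equations}

We argue formally for a moment, with $g=0$. Insert $u=\eps\cR a+\eps^2V$ in \eqref{el}, where the profiles depend on
$\tau=\eps t$, $\theta=x_1-ct$ and $z$. The terms of order $\eps$ vanish. Those of order $\eps^2$ vanish if
\begin{equation}\label{corr}
c^2\partial_\theta^2V-\dv_0(\bC\nabla_0V+K)=0,\qquad (\bC\nabla_0V+K)\,e_3|_{z=0}=0,
\end{equation}
where
\begin{equation}\label{defK}
K=N(E[a],E[a])+2c\,\cR\partial_\tau a\otimes e_1 .
\end{equation}
The solvability condition for \eqref{corr} at frequency $k\neq0$ is
\begin{equation}\label{Pi}
\Pi K(k):=|k|^{-1/2}\int_0^\infty\hat K(k,z):\overline{\nabla_kR_k}\dd z=0 .
\end{equation}
From \eqref{defB} and $\int|R_k|^2\dd z=|k|^{-1}$ we obtain
\begin{equation}\label{Pi2}
\Pi\,N(E[a_1],E[a_2])=\widehat{B(a_1,a_2)},\qquad \Pi(\cR b\otimes e_1)=\frac{\hat b}{ik}.
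\end{equation}
So \eqref{Pi} is the equation \eqref{amp} with $h=0$. For a cylindrical wave the amplitude $\eps$ becomes
$\eps(ct)^{-1/2}$, and the slow time becomes its primitive $\tau=2\eps\sqrt{t/c}$.

\subsection{Error analysis}

The quadratic stress in \eqref{defK} has a nonzero moment $\int K\dd\theta$ in general. Solving \eqref{corr} gives
$\nabla_0V\in L^2$, but only $\|\hat V(k)\|\lesssim|k|^{-1}$. This is a difficulty because slow derivatives of $V$
itself appear in the residual. Following \cite{CW1}, we replace $K$ by a moment-zero approximation $K_p$. Then
$K-K_p$ has size $p^{1/2}$ and the new corrector $V_p$ has size $p^{-1/2}$.

On a cylindrical front a slow derivative gains a factor $1/t$. The two errors $p^{1/2}$ and $t^{-1}p^{-1/2}$
balance when
\[
p=1/t .
\]
With this choice the residual is $O(\eps^2/t)$, which is also the size of the interactions involving body waves.
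Its time integral is $O(\eps^2|\log\eps|)$.

To close the energy estimate we need $\int|\nabla w|_{4,\infty}\dd t\lesssim1$ on an interval of length $\eps^{-2}$.
Sobolev's inequality misses this by a logarithm. We recover a power of $\eps$ from a Strichartz estimate for the
linear traction-free problem.

\section{Analysis of profile equations}\label{prof}

\subsection{The amplitude equation}

Local existence for equations like \eqref{amp} is known \cite{H2,B}. We give a short proof because we need
parameters, a continuation criterion, and the behavior at $k=0$.

\begin{prop}\label{exist}
Let $y$ range over $S^1$ or $\R$. Let the real functions $a(0,y,\cdot)$ and $h(\tau,y,\cdot)$ be smooth with values
in $H^\infty(\R)$ and compactly supported in $y$. Then \eqref{amp} has a unique solution that is smooth in
$(\tau,y)$ with values in $H^\infty(\R)$, on a maximal interval $[0,\tau_*)$. If $\tau_*<\infty$, then
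\[
\int_0^{\tau_*}\sup_{y,\theta,z}|\partial_\theta E[a]|\dd\tau=\infty .
\]
\end{prop}

\begin{proof}
Since $\cT$ is symmetric and invariant under translations,
\begin{equation}\label{cancel}
\cT(a,b,\partial_\theta b)=-\tfrac12\cT(\partial_\theta a,b,b).
\end{equation}
Apply $\partial_\theta^m$ to \eqref{amp} and multiply by $\partial_\theta^ma$. For $m=0$ the nonlinear term
contributes nothing. For $m\ge1$, by \eqref{cancel}, it contributes a combination of the terms
$\cT(\partial_\theta^ia,\partial_\theta^ja,\partial_\theta^ma)$ with $i,j\ge1$ and $i+j=m+1$. The
Gagliardo--Nirenberg inequality in $\theta$, applied for each $z$, gives
$\||\partial_\theta^iE|\,|\partial_\theta^jE|\|\lesssim\|\partial_\theta E\|_{L^\infty}\|\partial_\theta^mE\|$. Thus
\begin{equation}\label{tame}
\frac{\rm d}{{\rm d}\tau}\|a\|_{H^m}\le C_m\big(\|\partial_\theta E[a]\|_{L^\infty}\|a\|_{H^m}+\|h\|_{H^m}\big),
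\qquad \|\partial_\theta E[a]\|_{L^\infty}\lesssim\|a\|_{H^3}.
\end{equation}
The same bounds hold for the equation truncated to $|k|\le n$, which is an ordinary differential equation in $L^2$.
In the same way, \eqref{Eb} and \eqref{cancel} show that solutions of
$2c\,\partial_\tau b+\partial_\theta B(a,b)=h'$ satisfy
\begin{equation}\label{linamp}
\frac{\rm d}{{\rm d}\tau}\|b\|_{H^m}\le C_m\big(\|a\|_{H^{m+3}}\|b\|_{H^m}+\|h'\|_{H^m}\big).
\end{equation}
By \eqref{tame} the truncated solutions are bounded in every $H^m$ on an interval independent of $n$ and $y$. By
\eqref{linamp} they converge, and the limit is the only solution. Applying \eqref{linamp} to successive difference
quotients shows that the solution depends smoothly on any parameter on which the data depend smoothly. The last
assertion follows from \eqref{tame} and Gronwall's lemma.
\end{proof}

\begin{prop}\label{low}
Let $\tau_1<\tau_*$.

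(a) In Theorem \ref{main}, each $\partial_\tau^ma(\tau)$ satisfies \eqref{classA} uniformly on $[0,\tau_1]$.

(b) In Theorem \ref{main2}, $|\partial_\tau^m\partial_y^l\hat a|\lesssim|k|^{1/2}\langle k\rangle^{-n}$ on
$[0,\tau_1]$ for all $m,l,n$, and $a$ has compact support in $y$.
\end{prop}

\begin{proof}
Since $|\nabla_kR_k|\lesssim|k|$, the first formula in \eqref{Pi2} gives
\begin{equation}\label{Bhat}
|\widehat{B(a_1,a_2)}(k)|\lesssim|k|^{1/2}\|a_1\|\,\|a_2\| .
\end{equation}
The derivatives $\partial_\tau,\partial_y,\partial_\theta$ obey Leibniz's rule on $B$. Integrating \eqref{amp} in
$\tau$ therefore gives the bound in (b). The support property follows from uniqueness.

For (a), a change of variables in \eqref{defB} gives
$B(a_1(\rho\,\cdot),a_2(\rho\,\cdot))=\rho^{1/2}B(a_1,a_2)(\rho\,\cdot)$ for $\rho>0$. Hence
$\rho^{-3/2}a(\tau,\varphi,\rho\theta)$ also solves \eqref{amp}. Its datum is smooth in $(\rho,\varphi)$ with values
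in $H^\infty$, because $a_0\in\cA$. By smooth dependence, all the functions
$\partial_\tau^m\partial_\varphi^l(\theta\partial_\theta)^ja$ are bounded in $H^\infty$. The same scaling identity
shows that $\theta\partial_\theta$ obeys Leibniz's rule on $B$, up to a multiple of $B$. So \eqref{Bhat} implies that
all derivatives of $\partial_\theta B(a,a)$ in $\tau$ satisfy \eqref{classA}, and we integrate \eqref{amp} once more.
\end{proof}

\subsection{The corrector}

\begin{defn}\label{order}
A profile $P(\tau,y,\theta,z)$, given by its Fourier transform on $k\ne0$, has \emph{order} $\sigma\in\R$ if
\[
\|\partial_{\tau,y,z}^\alpha\hat P(\tau,y,k,\cdot)\|_{L^2(\R_+)}\le C_{\alpha,n}|k|^\sigma\langle k\rangle^{-n}
\quad\text{for all }\alpha,n,
\]
uniformly in $y$ and in $\tau\in[0,\tau_1]$.
\end{defn}

If $\hat a$ and its derivatives in $(\tau,y)$ are $O(|k|^\sigma\langle k\rangle^{-n})$ for all $n$, then $E[a]$ has
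order $\sigma$ and $\cR a$ has order $\sigma-1$. The operator $\partial_\theta$ raises the order by one. Profiles of
order $0$ lie in $H^\infty(\R\times\R_+)$. The product of two of them has order $0$, since
\[
\|\widehat{P_1P_2}(k,\cdot)\|_{L^2(\R_+)}\le\|P_1\|_{L^\infty_zL^2_\theta}\|P_2\| .
\]

\begin{prop}\label{corrector}
If the real profile $K$ has order $\sigma$ and $\Pi K=0$, then \eqref{corr} has a solution $V$ on $k\neq0$ such that
$\nabla_0V$ has order $\sigma$, $V$ has order $\sigma-1$, and $\hat V(-k)=\overline{\hat V(k)}$.
\end{prop}

\begin{proof}
At frequency $k$, the problem \eqref{corr} reads
\[
\int_0^\infty\big(\bC\nabla_k\hat V:\overline{\nabla_k\Phi}-c^2k^2\,\hat V\cdot\overline\Phi\big)\dd z
=-\int_0^\infty\hat K:\overline{\nabla_k\Phi}\dd z\quad\text{for all }\Phi\in H^1(\R_+).
\]
The right side vanishes for $\Phi=R_k$. When $k=\pm1$, \eqref{spec} gives a unique solution orthogonal to $R_k$,
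and $\|\hat V\|_{H^1}\lesssim\|\hat K\|$. The dilation $z\mapsto|k|z$ reduces every $k$ to this case, so
\[
|k|\,\|\hat V\|+\|\partial_z\hat V\|\le C\|\hat K\|
\]
with $C$ independent of $k$. The solution operator commutes with $\partial_\tau$ and $\partial_y$. The coefficient
of $\partial_z^2\hat V$ in \eqref{corr} is $-\operatorname{diag}(\mu,\mu,\lambda+2\mu)$, so the equation gives by
induction $\|\partial_z^j\nabla_k\hat V\|\lesssim\sum_{i\le j}|k|^{j-i}\|\partial_z^i\hat K\|$.
\end{proof}

\section{The exact solution near an approximate one}\label{exact}

In this section $U$ has residual $(f,F)$ on $[0,T]$, and $u$ is the exact solution with the same traction $g$. We
set
\[
w=u-U,\qquad n(t)=|\nabla U|_{8,\infty}+|\nabla w|_{4,\infty},
\]
and we let $\delta$ be any number such that
\begin{equation}\label{delta}
|\partial w(0)|_7+\sup_{[0,T]}\big(|f|_6+|F|_7\big)+\int_0^T\big(|f|_7+|\partial_tF|_7\big)\dd t\le\delta .
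\end{equation}
With $\Phi=\Sigma(\nabla U+\nabla w)-\Sigma(\nabla U)-\bC\nabla w$, the difference satisfies
\begin{equation}\label{weq}
\partial_t^2w-\dv(\bC\nabla w+\Phi+F)=-f,\qquad(\bC\nabla w+\Phi+F)e_3|_{z=0}=0 .
\end{equation}
The first estimate is the classical energy method for the traction problem; compare \cite{SN,K,WW}.

\begin{prop}[Energy estimate]\label{energy}
There is $\eta\in(0,\eta_0]$ such that, if $u$ exists on $[0,T]$ with $n\le\eta$ and $\int_0^Tn\dd t\le M$, then
$|\partial w|_7\le C(M)\,\delta$ on $[0,T]$.
\end{prop}

\begin{proof}
\textbf{1.)} Put $e(t)=|\partial w|_7$, $Z=(\partial_t,\partial_1,\partial_2)$ and $\mathbf A=D\Sigma(\nabla u)$. For
$|\alpha|\le7$, write
\[
Z^\alpha(\bC\nabla w+\Phi)=\mathbf A\nabla Z^\alpha w+H_\alpha .
\]
The function $\Phi$ vanishes when $\nabla w=0$. By the chain rule, $H_\alpha$ is therefore a sum of products of
derivatives of $\nabla U$ and $\nabla w$, with smooth coefficients. Each product has at least two factors, at least
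one of which comes from $w$. The total order is at most $7$, and no factor $\nabla w$ carries more than $6$
derivatives. After one more derivative, at most one factor $\nabla w$ carries more than $4$. We take the highest
such factor in $L^2$ and all other factors in $L^\infty$. The same count applies to $\Phi$, and we get
\begin{equation}\label{prod}
\|H_\alpha\|+\|\partial_tH_\alpha\|+|\Phi|_7\le C\,n\,e .
\end{equation}

\textbf{2.)} Let $v=Z^\alpha w$ and $H=H_\alpha+Z^\alpha F$. Apply $Z^\alpha$ to \eqref{weq} and multiply by
$\partial_tv$. Since $\mathbf A$ is symmetric,
\[
\frac{\rm d}{{\rm d}t}\int\Big(\tfrac12|\partial_tv|^2+\tfrac12\mathbf A\nabla v:\nabla v+H:\nabla v\Big)
=\int\Big(\tfrac12\partial_t\mathbf A\nabla v:\nabla v+\partial_tH:\nabla v-Z^\alpha f\cdot\partial_tv\Big).
\]
For small $\eta$, Korn's inequality holds with $\mathbf A$ in place of $\bC$. With $\bar e(t)=\sup_{[0,t]}e$, we
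deduce from \eqref{delta} and \eqref{prod} that
\[
\sum_{|\alpha|\le7}\|\partial Z^\alpha w(t)\|^2\le C\Big(\delta^2+\delta\,\bar e+\eta\,\bar e^{\,2}+\int_0^tn\,e^2\dd t'\Big).
\]

\textbf{3.)} The equation \eqref{weq} expresses $\partial_z^2w$ through $f$, $\dv(\Phi+F)$, and second derivatives of
$w$ with at most one $\partial_z$. Induction on the number of normal derivatives gives
\[
e\le C\Big(\sum_{|\alpha|\le7}\|\partial Z^\alpha w\|+\eta\,e+\delta\Big).
\]
For small $\eta$ it follows that $\bar e^{\,2}\le C\delta^2+C\int_0^tn\,\bar e^{\,2}\dd t'$, and Gronwall's lemma
applies.
\end{proof}

\begin{prop}[Decay on average]\label{average}
In the situation of Proposition \ref{energy}, suppose also that $\int_0^T|F|_4\dd t\le\delta$. Then
\[
\int_0^T|\nabla w|_{4,\infty}\dd t\le C(M)\,\langle T\rangle^{90/91}\,\delta .
\]
\end{prop}

\begin{proof}
\textbf{1.)} Let $A$ be the operator $-\dv\bC\nabla$ with form domain $H^1(\Omega)$, so that $\|A^{1/2}v\|$ is
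equivalent to $\|\nabla v\|$. Fix $j\le4$ and put $v=\partial_t^jw$. By the Riesz theorem there is $J(t)\in L^2$ such
that
\[
\int_\Omega\partial_t^j(\Phi+F):\nabla\psi=\langle J,A^{1/2}\psi\rangle\ \text{ for }\psi\in H^1,\qquad
\|J\|\lesssim|\Phi+F|_4 .
\]
Then \eqref{weq} becomes
\begin{equation}\label{abstr}
\partial_t^2v+Av=-\partial_t^jf-A^{1/2}J .
\end{equation}
By \eqref{prod} and Proposition \ref{energy}, $\int_0^T(\|J\|+\|\partial_t^jf\|)\dd t\lesssim\delta$.

\textbf{2.)} Let $\Lambda\ge1$, and let $P_\Lambda$ be the smooth cutoff to $\sqrt A\lesssim\Lambda$ of Proposition
\ref{strich}. That proposition and Duhamel's formula give
$\|\nabla P_\Lambda v\|_{L^4(0,T;L^\infty)}\lesssim\Lambda^{9/4}\delta$. For the remaining part we use \eqref{abstr}
at a fixed time:
\[
\|\nabla(1-P_\Lambda)v\|\lesssim\Lambda^{-1}\big(\|\partial_t^2v\|+\|\partial_t^jf\|\big)+\|J\| .
\]
Let $\ell(t)$ be the supremum of $\|\nabla v(t)\|_{L^2(\mathcal Q)}$ over the unit cubes $\mathcal Q\subset\Omega$.
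Choosing $\Lambda=\langle T\rangle^{1/13}$, we find
\[
\int_0^T\ell\dd t\lesssim\big(T^{3/4}\Lambda^{9/4}+T\Lambda^{-1}+1\big)\delta\lesssim\langle T\rangle^{12/13}\delta .
\]

\textbf{3.)} On each cube, $H^{6-j}\subset W^{4-j,\infty}$. We interpolate $H^{6-j}$ between $L^2$ and $H^{7-j}$,
where $\nabla v$ is $O(\delta)$. This gives $\|\nabla v\|_{W^{4-j,\infty}}\lesssim\ell^{1/7}\delta^{6/7}$. By
H\"older's inequality its integral is at most $C\langle T\rangle^{6/7+12/91}\delta$. Finally we sum over $j$.
\end{proof}

\begin{cor}\label{close}
Suppose that $|\nabla U|_{8,\infty}\le\eta/2$ on $[0,T]$, that $\int_0^T|\nabla U|_{8,\infty}\dd t\le M$, and that
\eqref{delta} holds. Put $\beta=90/91$ if $\int_0^T|F|_4\dd t\le\delta$, and $\beta=1$ otherwise. If
$\langle T\rangle^\beta\delta$ is small enough, depending on $M$, then $u$ exists beyond $T$ and
\[
\sup_{[0,T]}|\partial w|_7\le C(M)\,\delta,\qquad\int_0^T|\nabla w|_{4,\infty}\dd t\le C(M)\langle T\rangle^\beta\delta .
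\]
\end{cor}

\begin{proof}
Consider an interval $[0,T']\subset[0,T]$ on which $u$ exists, $|\nabla w|_{4,\infty}\le\eta/2$ and
$\int|\nabla w|_{4,\infty}\dd t\le1$. Proposition \ref{energy} gives the first bound there. The second follows from
$|\nabla w|_{4,\infty}\lesssim|\partial w|_7$ if $\beta=1$, and from Proposition \ref{average} otherwise. These
bounds improve both hypotheses on $w$, and they keep $\partial^2u$ bounded. Theorem \ref{local} and continuity allow
us to take $T'=T$.
\end{proof}

\section{Error analysis}\label{error}

\subsection{Moment-zero approximations}

\begin{defn}
Fix a smooth even function $\psi$ with $\psi=0$ on $[-1,1]$ and $\psi=1$ outside $[-2,2]$. For $0<p\le2$, the
\emph{moment-zero approximation} $P_p$ of a profile $P$ is defined by $\hat P_p=\psi(k/p)\hat P$.

For a profile that may depend on $p$, we write $P=\cO(b)$ if each derivative of $P$ with respect to
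$\partial_\tau,\partial_y,\partial_\theta,\partial_z$ and $p\,\partial_p$ has norm $O(b)$ in $L^2(\R\times\R_+)$,
uniformly in $(\tau,y)$. These derivatives are then $O(b)$ in $L^\infty$ as well.
\end{defn}

The next statement is the form that the estimates of \cite[Section 4.1]{CW1} take for our profiles.

\begin{prop}\label{mz}
Let $P$ have order $\sigma$.

(a) If $\sigma>-\frac12$, then $P_p=\cO(1)$ and $P-P_p=\cO(p^{\sigma+1/2})$.

(b) If $\sigma=-\frac12$, then $P_p=\cO(\langle\log p\rangle^{1/2})$.

(c) If $\sigma<-\frac12$, then $P_p=\cO(p^{\sigma+1/2})$.
\end{prop}

\begin{proof}
For $j\ge1$ the function $(p\,\partial_p)^j\psi(k/p)$ is bounded and supported in $p\le|k|\le2p$. By Plancherel's
theorem, the squares of the norms in question are bounded by the integral of $|k|^{2\sigma}\langle k\rangle^{-n}$,
with $n$ large. The integral is over $|k|\ge p$ for $P_p$ and over $|k|\le2p$ for $P-P_p$.
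\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $\tau_1$ and $T$ as in the statement, so that $\tau(t):=\eps s(t)\le\tau_1$ on $[0,T]$. Choose
$\chi\in C_c^\infty((\frac12,2))$ with $0\le\chi\le1$ and $\chi=1$ near $1$. For $t\ge1/2$ we place a vector profile
on the Rayleigh front by setting
\begin{equation}\label{sharp}
P^\sharp(t,x)=\chi\Big(\frac r{ct}\Big)\,Q_\varphi P\big(\tau(t),\varphi,r-ct,z\big),\qquad p=\frac1t .
\end{equation}
For a matrix profile we use $Q_\varphi PQ_\varphi^T$ instead.

\begin{lem}\label{front}
Let $P=\cO(b)$ and $1/2\le t\le T$. Then $|P^\sharp|_m\lesssim t^{1/2}b$ and $|P^\sharp|_{m,\infty}\lesssim b$ for all
$m$. The differences
\[
\nabla P^\sharp-(\nabla_0P)^\sharp,\qquad \dv P^\sharp-(\dv_0P)^\sharp,\qquad\partial_tP^\sharp+c\,(\partial_\theta P)^\sharp
\]
satisfy the same bounds with $b/t$ in place of $b$.
\end{lem}

\begin{proof}
On the support of $\chi$ we have $r\sim t$ and ${\rm d}x=r\dd\varphi\dd\theta\dd z$. Since $\eps\lesssim t^{-1/2}$,
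we have $|\partial_t^j\tau|\lesssim t^{-j}$, and also $t\,\partial_tp=-p$. Hence every derivative in $(t,x)$ that does
not act through $\theta$ or $z$ produces a factor $O(1/t)$. We call such a derivative \emph{slow}. The three
differences consist of the terms with a slow derivative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{1.) The approximate solution.} Write $E=E[a]$ and $\dot a=\partial_\tau a$. By Proposition \ref{low}(a), the
profiles $E$, $\cR\dot a$ and $K$ in \eqref{defK} have order $0$. By \eqref{Pi2} and \eqref{amp}, $\Pi K=0$. Let $V$ be
given by Proposition \ref{corrector}. Then $(V_p,K_p)$ satisfies \eqref{corr}, and Proposition \ref{mz} with $p=1/t$
gives
\begin{equation}\label{sizes}
K-K_p=\cO(t^{-1/2}),\qquad\nabla_0V_p=\cO(1),\qquad V_p=\cO(t^{1/2}).
\end{equation}
Let $\kappa(t)$ be smooth, equal to $0$ for $t\le1/2$ and to $1$ for $t\ge1$. Define
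\[
U=\eps U_1+\eps^2U_2,\qquad U_1=u_B+\cW[a(\tau(t))],\qquad U_2=\frac{\kappa}{ct}\,V_p^\sharp .
\]
By Propositions \ref{body} and \ref{far}, Lemma \ref{front} and \eqref{sizes}, we have for all $m$
\begin{equation}\label{Usize}
|\nabla U_1|_m\lesssim1,\qquad|\nabla U_1|_{m,\infty}+|\partial U_2|_m\lesssim\langle t\rangle^{-1/2},\qquad
|\partial U_2|_{m,\infty}\lesssim\langle t\rangle^{-1}.
\end{equation}
In particular $|\nabla U|_{8,\infty}\lesssim\eps$ and $\int_0^T|\nabla U|_{8,\infty}\dd t\lesssim\eps\sqrt T\lesssim1$.

\textbf{2.) Choice of the residual.} The profile
\[
Y=\bC\nabla_0V_p+K_p-2c\,\cR\dot a\otimes e_1=\bC\nabla_0V_p+N(E,E)-(K-K_p)
\]
is $\cO(1)$. By \eqref{corr},
\begin{equation}\label{Y}
\dv_0Y=c^2\partial_\theta^2V_p-2c\,\partial_\theta\cR\dot a,\qquad Ye_3|_{z=0}=0 .
\end{equation}
Also $\bC\nabla U_1e_3=0$ on $z=0$. Therefore $U$ has the residual
\[
F=\Sigma(\nabla U)-S,\qquad f=\partial_t^2U-\dv S,\qquad\text{where}\quad
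S=\eps\,\bC\nabla U_1+\frac{\eps^2\kappa}{ct}\,Y^\sharp .
\]
We claim that
\begin{equation}\label{claim}
|f|_8+|F|_8\lesssim\eps^2\langle t\rangle^{-1}\quad\text{on }[0,T].
\end{equation}
For $t\le1$ this holds because the terms of order $\eps$ cancel and $\tau'=O(\eps)$. In steps 3 and 4 we assume
$t\ge1$, and $O(\cdot)$ refers to the norm $|\cdot|_8$.

\textbf{3.) The stress.} By \eqref{Usize}, the cubic remainder in $\Sigma(\nabla U)$ and the quadratic terms that
contain $U_2$ are $O(\eps^3/t)$. The quadratic terms that contain $u_B$ are $O(\eps^2/t)$, since
$|\nabla u_B|_{8,\infty}\lesssim1/t$. By Proposition \ref{far} and the isotropy of $N$,
\[
N(\nabla\cW[a],\nabla\cW[a])=\frac1{ct}\,\chi\,N(E,E)^\sharp+O(t^{-3/2}).
\]
The extra factor $\chi$ can be dropped: where it differs from $1$ we have $|\theta|\gtrsim t$, and there $E$ and its
derivatives are bounded by $Ct^{-5/2}$. Next, Lemma \ref{front} and \eqref{sizes} give
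\[
\bC\nabla U_2=\frac1{ct}(\bC\nabla_0V_p)^\sharp+O(1/t),\qquad\frac1{ct}(K-K_p)^\sharp=O(1/t).
\]
These are the two errors that the choice $p=1/t$ balances. Adding up, we get $F=O(\eps^2/t)$.

\textbf{4.) The force.} Let $\cW_t[b]$ denote $\partial_t\cW[b]$ for fixed $b$. Since $\cW[b]$ solves the linear
equation,
\[
\partial_t^2U_1-\dv\bC\nabla U_1=2\tau'\,\cW_t[\dot a]+\tau''\,\cW[\dot a]+(\tau')^2\,\cW[\partial_\tau^2a].
\]
Here $\tau'=\eps(ct)^{-1/2}$. By Propositions \ref{low}(a) and \ref{far}, the right side equals
\[
-\frac{\eps}{ct}\,2c\,(\partial_\theta\cR\dot a)^\sharp+O(\eps t^{-3/2}+\eps^2t^{-1}).
\]
In $\partial_t^2U_2-\frac{c^2}{ct}(\partial_\theta^2V_p)^\sharp$, each term has either one slow derivative and the
profile $\partial_\theta V_p=\cO(1)$, or two slow derivatives and the profile $V_p=\cO(t^{1/2})$. This difference is
therefore $O(t^{-3/2})$. So is $\frac1{ct}\big(\dv Y^\sharp-(\dv_0Y)^\sharp\big)$. The remaining terms of $f$ cancel
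by \eqref{Y}. This proves \eqref{claim}.

\textbf{5.) Conclusion.} Near $t=0$, the function $U$ is the linear solution with the same data as $u$. Computing
time derivatives from the equations gives $|\partial w(0)|_7\lesssim\eps^2$. By \eqref{claim}, both \eqref{delta} and
$\int_0^T|F|_4\dd t\le\delta$ hold with $\delta=C\eps^2|\log\eps|$. Since
\[
\langle T\rangle^{90/91}\delta\lesssim\eps^{2/91}|\log\eps|\longrightarrow0,
\]
Corollary \ref{close} applies. Together with the bound for $|\partial U_2|_7$ in \eqref{Usize}, it gives $T_\eps>T$
and \eqref{err1}. Letting $\tau_1\to\tau_*$ gives \eqref{life}.

The corollary also shows that $\int_0^T\|\partial_t\nabla w\|_{L^\infty}\dd t\to0$. By Propositions \ref{body} and
\ref{far} and by \eqref{Usize},
\[
\|\partial_t\nabla U\|_{L^\infty}=c\,\tau'(t)\,\|\partial_\theta E[a(\tau(t))]\|_{L^\infty}+O(\eps/t),\qquad t\ge1 .
\]
Integration in $t$ gives \eqref{bkm}. The last assertion is contained in Proposition \ref{exist}.
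\end{proof}

\section{Extension to pulses driven from the boundary}\label{ext}

We now prove Theorem \ref{main2}. The front is planar and the cutoff is fixed at $p=\eps$. The moment of $G$ makes
the profiles more singular at $k=0$. We compensate for this by using the fact that \eqref{delta} contains the time
integral of $\partial_tF$ and not of $F$.

\begin{proof}[Proof of Theorem \ref{main2}]
\textbf{1.) Scaling.} Replace $u$ by $\eps^{-1}u(\eps t,\eps x)$. This preserves \eqref{el}(a) and the size of
$\nabla u$, and the time interval becomes $[0,T]$ with $T=\tau_1/\eps$. Put
\[
\tau=\eps t,\qquad y=\eps x_2,\qquad\theta=x_1-ct,\qquad p=\eps,\qquad L=|\log\eps|^{1/2}.
\]
The traction becomes $\eps^2G(\tau,c\tau+\eps\theta,y,\theta)=\eps^2G_0+\eps^3G_1$, where $G_1$ and its derivatives
decrease rapidly in $\theta$, uniformly in $\eps$. Derivatives in $p$ are not needed here, and we omit them from the
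notation $\cO$. All profiles have compact support in $y$. Thus a profile $P=\cO(b)$ defines a function of $(t,x)$ with
\begin{equation}\label{conv}
|P|_m\lesssim\eps^{-1/2}b,\qquad|P|_{m,\infty}\lesssim b .
\end{equation}
On profiles we have $\partial_t=-c\,\partial_\theta+\eps\partial_\tau$, $\nabla P=\nabla_0P+\eps\,\partial_yP\otimes e_2$,
and $\dv P=\dv_0P+\eps\,\partial_yPe_2$.

\textbf{2.) The corrector.} By Proposition \ref{low}(b), $E=E[a]$ has order $\frac12$ and $\cR a$ has order
$-\frac12$. Define
\[
K=N(E,E)+2c\,\cR\partial_\tau a\otimes e_1+K^\perp+K^G,
\]
where
\[
K^\perp=\bC(\partial_y\cR a\otimes e_2)+\big(\partial_\theta^{-1}\partial_y\bC E\,e_2\big)\otimes e_1,\qquad
\hat K^G=-e^{-|k|z}\,\hat G_0\otimes(e_3-i\operatorname{sgn}(k)\,e_1).
\]
The profile $K$ has order $-\frac12$. Since $\cR a\cdot e_2=0$, we have
\[
\bC(\cR a\otimes e_2)=\mu(\cR a\otimes e_2+e_2\otimes\cR a),\qquad\bC E\,e_2=\lambda(\tr E)\,e_2 .
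\]
So every nonzero entry of $K^\perp$ has an index equal to $2$, and $\Pi K^\perp=0$. Next, $\dv_0K^G=0$ and
$K^Ge_3|_{z=0}=-G_0$, so integration by parts gives $\Pi K^G=|k|^{-1/2}\hat G_0\cdot\overline{R_k(0)}$. By
\eqref{Pi2}, \eqref{amp} and \eqref{forcing}, we conclude that $\Pi K=0$.

Let $V$ be given by Proposition \ref{corrector}. Proposition \ref{mz} yields
\begin{gather*}
E-E_p=\cO(\eps),\qquad\cR a_p,\ \nabla_0V_p=\cO(L),\qquad V_p=\cO(\eps^{-1}),\\
N(E,E)-N(E,E)_p=\cO(\eps^{1/2}).
\end{gather*}
We take $U=\eps\,\cR a_p+\eps^2V_p$. It vanishes for $t\le0$, and
\begin{equation}\label{gradU}
\nabla U=\eps E+\cO(\eps^2L).
\end{equation}
In particular $|\nabla U|_{8,\infty}\lesssim\eps$, and its integral over $[0,T]$ is bounded.

\textbf{3.) The residual.} Put
\begin{gather*}
Y=\bC(\partial_y\cR a_p\otimes e_2)+\bC\nabla_0V_p+N(E,E)_p,\\
X=\eps^2e^{-\eps z}(G_0-G_{0,p})\otimes e_3+\eps^3e^{-z}G_1\otimes e_3,\qquad S=\eps\,\bC E_p+\eps^2Y+X .
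\end{gather*}
By \eqref{corr}, $Ye_3=G_{0,p}$ on $z=0$. Hence $Se_3$ is the prescribed traction, and $U$ has the residual
$F=\Sigma(\nabla U)-S$, $f=\partial_t^2U-\dv S$. The function $G_0-G_{0,p}$ has norm $O(\eps^{1/2})$ in $L^2(\R)$ and
spectrum in $|k|\le2\eps$. It follows that
\[
X=\cO(\eps^2),\qquad\partial_tX,\ \dv X=\cO(\eps^3).
\]
By \eqref{gradU},
\[
F=\eps^3\,\bC(\partial_yV_p\otimes e_2)+\eps^2\big(N(E,E)-N(E,E)_p\big)-X+\cO(\eps^3L),
\]
so $F=\cO(\eps^2)$. The time derivative of the first term is $\cO(\eps^3L)$, because $\partial_\theta V_p=\cO(L)$. On
the second term, which has spectrum in $|k|\le2\eps$, the time derivative gains a factor $\eps$. Thus
$\partial_tF=\cO(\eps^3L)$.

In $f$, the terms of order $\eps$ cancel because $\cR a_p$ is a Rayleigh wave. Since $\dv_0K^G=0$, the terms of order
$\eps^2$ add up to $c^2\partial_\theta^2V_p-\dv_0(\bC\nabla_0V_p+K_p)=0$. What remains is
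\[
f=\eps^3\big(\partial_\tau^2\cR a_p-2c\,\partial_\tau\partial_\theta V_p-\partial_yYe_2\big)
+\eps^4\partial_\tau^2V_p-\dv X=\cO(\eps^3L).
\]

\textbf{4.) Conclusion.} By \eqref{conv}, the inequality \eqref{delta} holds with $\delta=C\eps^{3/2}L$. Since
$\langle T\rangle\delta\lesssim\eps^{1/2}L\to0$, Corollary \ref{close} shows that $u$ exists on $[0,T]$. With
\eqref{gradU} it gives $|\nabla u-\eps E|_7\lesssim\eps^{3/2}L$. This controls the $L^\infty$ and $L^2$ norms.
Returning to the original variables leaves the first unchanged and multiplies the second by $\eps^{3/2}$.
\end{proof}

\appendix
\section{Estimates for linear waves}\label{lin}

\subsection{Plane wave expansion}

We recall the spectral representation of the traction-free operator $A=-\dv\bC\nabla$ from \cite{DG}. Let
$c_P=\sqrt{\lambda+2\mu}$ and $c_S=c_{SV}=c_{SH}=\sqrt\mu$. For $j\in\{P,SV,SH\}$ and $\xi=\rho\omega$ with
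$\omega\in S^2$, $\omega_3<0$, let $\Psi_j(x,\xi)$ be the plane wave of type $j$ with wave vector $\xi$ and unit
polarization, plus the waves that the free surface reflects. For $\xi=k\nu_\alpha\in\R^2$, let
$\Psi_R(x,\xi)=k^{1/2}e^{i\xi\cdot x'}Q_\alpha R(kz)$ and $c_R=c$. Put $d_j=3$ for body waves and $d_R=2$. Then, with
$v_j(\xi)=\int_\Omega v\cdot\overline{\Psi_j}\dd x$,
\begin{equation}\label{expand}
\begin{split}
&\|v\|^2=\sum_j(2\pi)^{-d_j}\int|v_j|^2\dd\xi,\\
&m(\sqrt A)\,v=\sum_j(2\pi)^{-d_j}\int m(c_j|\xi|)\,v_j(\xi)\,\Psi_j(\cdot,\xi)\dd\xi .
\end{split}
\end{equation}
The linear solution is $\re e^{-it\sqrt A}(u_0+iA^{-1/2}u_1)$. Its term $j=R$ is $\cW[a_0]$, with $a_0$ as in
\eqref{a0}, and $u_B$ is the sum of the other three.

Each body mode is a sum of at most three terms $b(\omega)e^{i\rho\,\zeta(\omega)\cdot x}$, which we call
\emph{channels}. The incident wave and its mirror image have $\zeta=(\omega',\pm\omega_3)$ and $|b|\le1$. The wave
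converted to the other speed $c_l$ has
\[
\zeta=\big(\omega',(c_j^2/c_l^2-|\omega'|^2)^{1/2}\big),
\]
where the root is positive or positive imaginary. Put $q=|\omega'|/c_j$ and $\eta_l=(c_l^{-2}-q^2)^{1/2}$. By the
classical reflection formulas \cite[Chapter 5]{AkR}, the coefficient of the converted wave is a bounded vector times
\[
\frac{4q\,\eta_j\,(c_S^{-2}-2q^2)}{\Delta(q)},\qquad\Delta(q)=(c_S^{-2}-2q^2)^2+4q^2\eta_P\eta_S .
\]
On $[0,c_S^{-1}]$ the second term of $\Delta$ is nonnegative or purely imaginary. So $\Delta$ can vanish only if both
terms do, which forces $c_P^2=2c_S^2$, that is, $\lambda=0$. Since $\eta_j=|\omega_3|/c_j$, converted waves satisfy
\begin{equation}\label{conversion}
|b(\omega)|\lesssim|\omega_3| .
\end{equation}
The Rayleigh mode, divided by $k^{1/2}$, is a sum of two channels of the same form, with $\omega\in S^1$ and
$\re\zeta=(\omega,0)$.

\begin{lem}\label{angular}
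Uniformly in $X\in\R^3$, the integral $\int|b(\omega)|\,\langle c_jt+X\cdot\re\zeta(\omega)\rangle^{-2}\dd\omega$ is
$O(\langle t\rangle^{-1})$ for each body channel and $O(\langle t\rangle^{-1/2})$ for each Rayleigh channel.
\end{lem}

\begin{proof}
We have
\[
\int_{S^2}\langle t+X\cdot\omega\rangle^{-2}\dd\omega=\frac{2\pi}{|X|}\int_{t-|X|}^{t+|X|}\langle t'\rangle^{-2}\dd t'
\lesssim\langle t\rangle^{-1},
\]
as one sees by separating the cases $|X|\le|t|/2$ and $|X|>|t|/2$. This settles the incident and mirror waves. It
also settles the directions in which the converted wave is evanescent, since there
$X\cdot\re\zeta=(X',0)\cdot\omega$. In the other directions we use the unit vector $\omega^*=c_l\zeta/c_j$ as the
variable. The surface measures are ${\rm d}\omega={\rm d}\omega'/|\omega_3|$ and
${\rm d}\omega^*=\text{const}\,{\rm d}\omega'/\zeta_3$. By \eqref{conversion}, $|b|\dd\omega\lesssim{\rm d}\omega^*$,
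and the same bound applies.

On the circle, the case $|X|\le c|t|/2$ is immediate. Otherwise we use that the set where $X\cdot\omega$ lies in a
given unit interval has measure $O(|X|^{-1/2})$.
\end{proof}

\begin{prop}\label{body}
For all $m$, we have $|\partial u_B|_m\lesssim1$ and $|\partial u_B|_{m,\infty}\lesssim\langle t\rangle^{-1}$.
\end{prop}

\begin{proof}
The first bound follows from conservation of energy for tangential derivatives, and from the equation for normal
ones. For the second, let $v\in C_c^\infty(\Omega)$. Then $v_j(\rho\omega)$ is smooth in $\rho\ge0$, with derivatives
bounded uniformly in $\omega$. They decrease rapidly, because $(A^nv)_j=(c_j\rho)^{2n}v_j$. By \eqref{expand}, a
derivative of $\partial u_B$ is a sum of integrals
\[
\int b(\omega)\int_0^\infty e^{i\rho(\pm c_jt+\zeta\cdot x)}\,\rho^2\,\gamma(\rho,\omega)\dd\rho\dd\omega ,
\]
where $\gamma$ has the same properties as $v_j$. Since $\operatorname{Im}\zeta\cdot x\ge0$, two integrations by parts
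bound the inner integral by $C\langle\pm c_jt+x\cdot\re\zeta\rangle^{-2}$. Now apply Lemma \ref{angular}.
\end{proof}

\begin{prop}\label{strich}
Let $P_\Lambda=m_0(\sqrt A/\Lambda)$, where $m_0\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. Then
\[
\big\|\nabla A^{-1/2}P_\Lambda e^{\pm it\sqrt A}v\big\|_{L^4(\R;L^\infty(\Omega))}\le C\Lambda^{5/4}\|v\| .
\]
\end{prop}

\begin{proof}
We use the usual $TT^*$ argument, one channel at a time. Let $m\in C_c^\infty((0,\infty))$. By \eqref{expand}, the
components of $\nabla A^{-1/2}m(\sqrt A)e^{it\sqrt A}v$ are finite sums of expressions
\[
\mathsf T\gamma(t,x)=\iint e^{i\rho(c_jt+\zeta(\omega)\cdot x)}\,\tilde m(\rho)\,\tilde b(\omega)\,\gamma(\rho,\omega)\dd\rho\dd\omega ,
\]
with $\tilde m\in C_c^\infty((0,\infty))$, $|\tilde b|\lesssim|b|\lesssim1$ and $\|\gamma\|\lesssim\|v\|$. We
integrate by parts twice in $\rho$ in the kernel of $\mathsf T\mathsf T^*$. At the pair of points $(t,x)$,
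$(t',\tilde x)$, that kernel is bounded by
\[
C\int|b|\,\big\langle c_j(t-t')+(x-\tilde x)\cdot\re\zeta\big\rangle^{-2}\dd\omega\lesssim|t-t'|^{-1/2}.
\]
By the Hardy--Littlewood--Sobolev inequality, $\mathsf T\mathsf T^*$ maps $L^{4/3}L^1$ to $L^4L^\infty$. So
$\mathsf T$ maps $L^2$ to $L^4L^\infty$. The half-space is invariant under dilations, so the corresponding bound for
$m(\sqrt A/\rho)$ is $C\rho^{3/2-1/4}$. It remains to sum over $\rho=2^{-n}\Lambda$, $n\ge0$.
\end{proof}

\subsection{The far field of a Rayleigh wave}

\begin{prop}\label{far}
Let $a\in\cA$, and define $\sharp$ by \eqref{sharp}. The derivatives of $E[a]$ in $(\varphi,\theta,z)$ are
$O((1+|\theta|+z)^{-5/2})$. For all $m$ we have $|\cW[a]|_m\lesssim1$ and
$|\partial\cW[a]|_{m,\infty}\lesssim\langle t\rangle^{-1/2}$. For $t\ge1$,
\begin{equation}\label{farest}
\big|\nabla\cW[a]-(ct)^{-1/2}E[a]^\sharp\big|_m+\big|\partial_t\cW[a]+c\,(ct)^{-1/2}(\partial_\theta\cR a)^\sharp\big|_m\lesssim t^{-1}.
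\end{equation}
Each constant depends on finitely many of the constants in \eqref{classA}.
\end{prop}

The estimates are linear in $a$. By Proposition \ref{low}(a), they therefore also cover the terms that arise in
Section \ref{error} when a time derivative falls on $a(\tau(t))$.

\begin{proof}
\textbf{1.)} Say that $\gamma(k,z)$ is a \emph{symbol of type} $\sigma>-1$ if, for some $c_0>0$ and all $j,n$,
\[
|(k\partial_k)^j\gamma|\lesssim k^\sigma\langle k\rangle^{-n}e^{-c_0kz}.
\]
The part $k\sim\rho$ of $\int_0^\infty e^{ik\theta}\gamma\dd k$ is then
$O\big(\rho^{\sigma+1}\langle\rho(1+|\theta|+z)\rangle^{-n}\big)$, by integration by parts. Summing over dyadic
$\rho$, we get
\begin{equation}\label{osc}
\Big|\int_0^\infty e^{ik\theta}\gamma(k,z)\dd k\Big|\lesssim(1+|\theta|+z)^{-\sigma-1}.
\end{equation}
The case $\sigma=3/2$ gives the decay of $E[a]$. By Plancherel's theorem in $x'$, we have
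$|\cW[a]|_m^2\lesssim\iint\langle k\rangle^{2m}k^{-2}|\hat a|^2\dd k\dd\alpha<\infty$. The $L^\infty$ bound follows
from this, \eqref{farest} and Sobolev's inequality. It remains to prove \eqref{farest}.

\textbf{2.)} A derivative of $\cW[a]$ of order at least one is the real part of
\[
I=\int_0^\infty\!\!\int_{S^1}e^{ik(r\cos(\alpha-\varphi)-ct)}\,\gamma(\alpha,k,z)\dd\alpha\dd k ,
\]
where $\gamma$ and its derivatives in $\alpha$ have type $2$. For $r\le ct/2$, \eqref{osc} gives
$|I|\lesssim(t+z)^{-3}$. The $L^2$ norm of $I$ on this region is $O(t^{-3/2})$.

For $r\ge ct/2$ we separate the critical points $\alpha=\varphi$ and $\alpha=\varphi+\pi$ by a partition of unity.
The method of stationary phase gives
\[
\int_{S^1}e^{ikr\cos(\alpha-\varphi)}\gamma\dd\alpha
=e^{ikr}\Big(\sqrt{\frac{2\pi}{kr}}\,e^{-i\pi/4}\gamma(\varphi,k,z)+r^{-3/2}\gamma_1\Big)+e^{-ikr}\,r^{-1/2}\gamma_2 ,
\]
where $\gamma_1$ and $\gamma_2$ have types $\frac12$ and $\frac32$, uniformly in $(r,\varphi)$. For $kr\le1$ these
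bounds hold trivially, since $1\le(kr)^{-1/2}\le(kr)^{-3/2}$. By \eqref{osc}, with $\theta=r-ct$, the contributions of
$\gamma_1$ and $\gamma_2$ to $I$ are bounded by
\[
Cr^{-3/2}(1+|\theta|+z)^{-3/2}\qquad\text{and}\qquad Cr^{-1/2}(r+t+z)^{-5/2}.
\]
Both are $O(1/t)$ in $L^2(r\dd r\dd\varphi\dd z)$ on $r\ge ct/2$.

\textbf{3.)} By \eqref{defR} and \eqref{defW}, the remaining contribution is $r^{-1/2}$ times the derivative of
$Q_\varphi\cR a$ obtained by replacing $\partial_t$ with $-c\,\partial_\theta$ and $\nabla_{x'}$ with
$\nu_\varphi\partial_\theta$. On $r\ge ct/2$ we have
\[
\big|r^{-1/2}-(ct)^{-1/2}\chi(r/ct)\big|\lesssim r^{-1/2}\,|\theta|/t ,
\]
and $|\theta|(1+|\theta|+z)^{-5/2}$ is square integrable. So we may replace $r^{-1/2}$ by $(ct)^{-1/2}\chi$, at the
cost of $O(1/t)$ in $L^2$. The result differs from the corresponding derivative of the $\sharp$ terms in
\eqref{farest} only by terms with a slow derivative. These are $O(1/t)$ in $L^2$ as well.
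\end{proof}

\end{document}
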